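# Constant-Depth BosonSampling Hides Gaussian Permanents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study BosonSampling with single-photon inputs and a constant number of layers of beam splitters. We show that there is an absolute constant $D$ such that a classical sampler for networks of depth $D$, with total variation error $\varepsilon$ and running time polynomial in the network size and $1/\varepsilon$, would place Gaussian permanent estimation in $\mathsf{BPP}^{\mathsf{NP}}$. Approximate BosonSampling is therefore hard at constant depth under the original Permanent-of-Gaussians Conjecture of Aaronson and Arkhipov, whose own reduction uses polynomial depth. Moreover, we show that exact sampling is hard at depth three unless the polynomial hierarchy collapses. This depth is best possible. The two results answer two questions of Brod.

## 1 Introduction

Sampling problems supply much of the evidence that quantum devices cannot be simulated classically. A basic example is BosonSampling, in which single photons pass through a network of beam splitters and are counted at the output. Aaronson and Arkhipov [1] proved that an approximate classical sampler would let a $\mathsf{BPP}^{\mathsf{NP}}$ machine estimate the permanent of a Gaussian matrix. They deduced a collapse of the polynomial hierarchy from two conjectures. One of these, on anticoncentration, has been proved by Koehler and Leung [10]. The other is the Permanent-of-Gaussians Conjecture.

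This paper concerns the *depth* of the network. Optical transmission decays exponentially with depth, and deep lossy networks can be simulated classically [7]. The reduction in [1] uses depth $O(n\log m)$ for $n$ photons in $m$ modes. Go, Oh and Jeong [8] proved average-case hardness of output probabilities at logarithmic depth, but with an error tolerance too small to rule out approximate sampling. In the other direction, there are efficient classical algorithms for shallow networks of small treewidth [14] and for constant-depth networks with enough noise [12].

At constant depth, Brod [3] showed that *exact* sampling is hard with four layers and easy with two. He asked what happens with three layers. He also asked whether the gap in depth between his theorem and that of [1] can be closed:

> *Is approximate BosonSampling still hard when the network has constant depth?*

We know of no earlier reduction from Gaussian permanent estimation to approximate sampling of constant-depth networks.

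### 1.1 Our Results

A *network of depth $D$* starts with zero or one photon in each mode. It applies $D$ layers of two-mode unitaries, each layer acting on disjoint pairs of modes, and then counts the photons in every mode. Any two modes may be paired. An *approximate sampler* is a classical algorithm which, given a network and $\varepsilon>0$, samples its outcome within total variation distance $\varepsilon$, in time polynomial in the network size and $1/\varepsilon$.

In the problem $|\mathrm{GPE}|^2_\pm$ of [1], one is given $\varepsilon,\delta>0$ and an $n\times n$ matrix $X$ of independent standard complex Gaussians. One must estimate $|\operatorname{Per}X|^2$ within $\pm\varepsilon\, n!$, with probability at least $1-\delta$, in time $\operatorname{poly}(n,1/\varepsilon,1/\delta)$.

**Theorem 1 (Main theorem).**

(a) *There is an absolute constant $D$ such that, if networks of depth $D$ have an approximate sampler, then $|\mathrm{GPE}|^2_\pm$ can be solved in $\mathsf{BPP}^{\mathsf{NP}}$.*

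(b) *If a polynomial-time classical algorithm samples every network of depth three, with each outcome probability correct to a factor of $2$, then $\mathsf P^{\#\mathsf P}=\mathsf{BPP}^{\mathsf{NP}}$.*

Neither part assumes a conjecture. The Permanent-of-Gaussians Conjecture asserts that estimating $\operatorname{Per}X$ to relative error $\varepsilon$ is $\#\mathsf P$-hard. By [1, Theorem 7] and [10], that problem is polynomial-time equivalent to $|\mathrm{GPE}|^2_\pm$. Under this conjecture, part (a) and Toda's theorem [17] show that an approximate sampler for depth $D$ would collapse the polynomial hierarchy.

The same conclusion follows for constant-depth qubit circuits, since they simulate constant-depth networks [3]. For qubit circuits of logarithmic depth it follows from the simulation of Oh [13]. Part (b), together with Brod's algorithm for depth two, determines the depth at which exact sampling becomes hard.

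Our constant is very large: the proof gives $D<2^{3010}$. The networks are specially designed and use long-range gates. We make no claim about noisy or geometrically local networks.

### 1.2 Our Techniques

**Approximate Sampling.** The proof in [1] hides $X$ as a submatrix of the network's unitary. At constant depth this is impossible, because each row of the unitary has boundedly many nonzero entries. One could try to flatten a deep network by teleportation, as in [3]. The required outcomes are then exponentially rare, and an approximate sampler may ignore them.

We instead hide $X$ in a matrix that depends on both the network and the outcome. We take many *donor* and *acceptor* subnetworks and join them by weak beam splitters with Gaussian coefficients. The total photon counts show which donors lost a photon and which acceptors gained one. If the detailed counts do not show which links were used, then all matchings of these donors to these acceptors interfere, and the amplitude is a permanent. Each entry is the inner product of a Gaussian vector with a vector determined by the outcome. By unitary invariance, the entry is Gaussian. Weak excitation followed by erasure of which-path information goes back to Cabrillo et al. [4], and Fefferman and Umans [6] obtain permanents from a superposition of matchings.

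The main task is to build the subnetworks, which we call *erasers*, in constant depth. We split one photon between the two ends of each edge of a bounded-degree graph. This creates a superposition of orientations. An extra photon at $v$ gives the same vertex counts as an extra photon at $w$ if we reverse a directed path from $v$ to $w$. Erasure is thus governed by percolation. Percolation was used to build photonic cluster states in [9], and related long-range effects of measuring shallow circuits are studied in [2, 11].

Two difficulties remain. First, different paths may cancel. We find a path with a short decision tree, so cancellation involves only a few random phases and can be bounded. Second, erasure fails with constant probability. We design the graph so that almost every outcome either identifies the link exactly or leaves it very uncertain. The identified links then factor out of the permanent.

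**Exact Sampling.** We encode a permanent directly, without simulating qubit gates. In a suitable bipartite graph of maximum degree three, the edges serve as modes and each vertex needs at most two beam splitters.

## 2 Preliminaries

**Notation.** We write $[k]=\{1,\dots,k\}$, and $\|\cdot\|$ is the Euclidean norm. A standard complex Gaussian $g$ has $\mathbb E|g|^2=1$. Implied constants are absolute. We use the same symbol for a unitary on modes and for its action on states of photons. Gate entries are rounded to polynomially many bits. This changes the outcome distribution by an exponentially small amount, which in Section 3 we absorb into the sampler's error.

Any unitary on $k$ modes can be implemented in depth at most $2k-1$ [15]. We also need approximate counting.

**Lemma 1 (Stockmeyer [16]).** *Given a Boolean circuit and $\eta>0$, a $\mathsf{BPP}^{\mathsf{NP}}$ machine can estimate its acceptance probability to relative error $\eta$, with failure probability at most $\eta$, in time polynomial in the circuit size and $1/\eta$.*

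The following consequence is the form in which [1] uses a sampler.

**Lemma 2.** *Suppose that depth $D$ has an approximate sampler. Let $p$ be the law of a polynomial-time computable function of the outcome of a depth-$D$ network. Given the network, $r$ and $\eta$, a $\mathsf{BPP}^{\mathsf{NP}}$ machine can compute $\hat p(r)$, in time polynomial in the size and $1/\eta$, so that for every distribution $q$ and every $t>0$,*
$$\Pr_{r\sim q}\big[\,|\hat p(r)-p(r)|>t\,q(r)\,\big]\le 3\eta/t+\eta .$$

*Proof.* Run the sampler with error $\eta$, and let $\tilde p$ be the resulting law of the function. Estimate $\tilde p(r)$ by Lemma 1. Unless that estimate fails, the error is at most $\eta\tilde p(r)+|\tilde p(r)-p(r)|$. These bounds sum over $r$ to at most $3\eta$. Apply Markov's inequality. ∎

**Useful Inequalities.** Two elementary estimates will be needed.

**Lemma 3.** *Let $P$ be a polynomial of degree at most one in each of $k$ variables, and let $c>0$ be the largest modulus of its coefficients. For independent uniform phases $z_1,\dots,z_k$,*
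$$|P(z)|\le 2^kc,\qquad \mathbb E|P(z)|^2\ge c^2,\qquad \mathbb E|P(z)|^{-1/2}\le 2^kc^{-1/2}.$$

*Proof.* The first two bounds are the triangle inequality and Parseval's identity. For the third, note that $|a+be^{i\phi}|\ge\max\{|a|,|b|\}\,|\sin(\phi+\phi_0)|$ for some $\phi_0$, and that $\mathbb E|\sin\phi|^{-1/2}\le2$. Write $P=P_0+z_kP_1$ and average over $z_k$. Then apply induction to whichever $P_i$ contains the largest coefficient. ∎

For a probability vector $a$ on $M$ points, let $H(a)$ be the sum of its entries that exceed $M^{-2/3}$.

**Lemma 4.** *Let $M=mK$, let $a,b$ be probability vectors on $[M]$, and let $\alpha,\beta:[K]\to[M]$ be independent uniformly random injections. Then $\sigma=mM\sum_k a_{\alpha(k)}b_{\beta(k)}$ satisfies*
$$\mathbb E|\sigma-1|\le 2H(a)+2H(b)+m^{1/2}M^{-1/6}.$$

*Proof.* Define $\sigma'$ in the same way after replacing entries above $M^{-2/3}$ by zero. Then $\sigma'\le\sigma$, $\mathbb E\sigma=1$ and $\mathbb E\sigma'\ge1-H(a)-H(b)$. The terms of $\sigma'$ have nonpositive covariances, since the entries are nonnegative and are sampled without replacement. Hence
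$$\operatorname{Var}\sigma'\le (mM)^2K\,(M^{-2/3}/M)^2=mM^{-1/3}.$$
Finally, $\mathbb E|\sigma-1|\le \mathbb E(\sigma-\sigma')+\sqrt{\operatorname{Var}\sigma'}+(1-\mathbb E\sigma')$. ∎

## 3 Approximate Sampling

In this section we prove Theorem 1(a). Let $h$ be a positive multiple of $16$, and put
$$s=h/16,\qquad B=2^{3000},\qquad M=B^h,\qquad m=2^h,\qquad K=M/m .$$
All our networks have size $2^{O(h)}$. We shall take $h=\Theta(\log(2n/\varepsilon\delta))$, with a sufficiently large constant.

### 3.1 Construction of the Eraser

**The graph.** There are $M$ vertices called *ports*, indexed by $[B]^h$. Each port $v$ is the root of its own complete $16$-ary tree $T_v$ of depth $h$. The leaves of these trees are called *terminals*. We identify the set of terminals with $\Sigma^h$, where $\Sigma=[B]\times[16]$.

Each terminal $t$ is the root of a further tree $L_t$ of depth $h$, in which the children of each non-leaf vertex are indexed by $\Sigma\times[16]$. The leaves of $L_t$ are thus pairs $(t',y)$ with $t'\in\Sigma^h$ and $y\in[16]^h$. For $t\ne t'$, we identify leaf $(t',y)$ of $L_t$ with leaf $(t,y)$ of $L_{t'}$.

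The paths in $L_t$ to the leaves $(t',\cdot)$ form a complete $16$-ary tree. So do the paths in $L_{t'}$ to the leaves $(t,\cdot)$. We call these two trees, glued along their leaves, the *channel* between $t$ and $t'$.

**The network.** Each edge has two modes, one at each endpoint. A balanced beam splitter puts one photon in their equal superposition. Each port has one more mode, its *port mode*. At every vertex we then apply an independent Haar-random unitary to all the modes there, and count photons. Let $U$ denote the collection of vertex unitaries. A vertex has at most $256B+1$ modes, so the total depth is less than $2^{3010}$.

We use the eraser in two ways. In an *acceptor*, a *token* means an occupied mode. In a *donor*, a token means an empty mode. In both cases we refer to the modes just before $U$ is applied. Everything in Sections 3.1 and 3.2 holds for both types.

Each edge carries exactly one token, and we direct the edge towards it. Let $\psi_v$ be the state before $U$ in which the port mode of $v$ is the only port mode with a token. It is the uniform superposition over all orientations of the graph. For an outcome $o$, define $u_o\in\mathbb C^M$ by
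$$u_o(v)=\langle o|U|\psi_v\rangle .$$

Since $U$ preserves the photon number at each vertex, $o$ determines the number of tokens at each vertex. We say that $o$ *reveals* $v$ if some set $R$ of non-leaf vertices of $T_v$ holds more tokens than there are edges meeting $R$. This can be decided in polynomial time by dynamic programming on $T_v$. An outcome that reveals no port is *silent*.

Call $v$ *closed* in an orientation if $T_v$ has no directed path from $v$ to a terminal. In a uniformly random orientation this has probability $c_h$, where $c_0=0$ and $c_{i+1}=((1+c_i)/2)^{16}$. By induction $c_h\le1/2$. Put $\theta=1-c_h$.

**Lemma 5.** *If $o$ reveals $v$, then $u_o(w)=0$ for all $w\neq v$. In $\psi_v$, the orientations in which $v$ is closed produce only outcomes that reveal $v$, and the other orientations produce only silent outcomes. In particular,*
$$\sum_{o\text{ silent}}|u_o(v)|^2=\theta\qquad\text{for every }U\text{ and }v.$$

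*Proof.* Suppose that exactly one port mode has a token. A set $R$ as above has an excess of tokens exactly when that port lies in $R$ and every edge meeting $R$ points to a vertex of $R$. In that case the port is $v$, and $v$ is closed. Conversely, if the port is $v$ and $v$ is closed, take $R$ to be the set of vertices reachable from $v$. ∎

We may therefore define a probability distribution on silent outcomes by
$$\pi(o)=\frac{\|u_o\|^2}{\theta M}.$$
On its support we write $\bar u_o=u_o/\|u_o\|$.

### 3.2 Delocalization

We show that a typical silent outcome says little about the port. Here $|\bar u_o|^2$ is the probability vector with entries $|\bar u_o(v)|^2$.

**Proposition 1.** *We have $\mathbb E_U\,\mathbb E_{o\sim\pi}\,H(|\bar u_o|^2)=O(e^{-h/32})$.*

The proof uses two lemmas. The constants in them do not depend on $B$, which is why a large $B$ suffices.

**Lemma 6.** *Let $v$ be a port and $W$ a set of $s$ other ports. There is a deterministic decision tree that reads the directions of at most $68h$ edges and then does one of the following:*

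1. *certifies that $v$ is closed;*
2. *exhibits a simple directed path of length $4h$ from $v$ to a port of $W$;*
3. *gives up.*

*On a uniformly random orientation, it gives up with probability at most $99e^{-h/32}$.*

*Proof.* We first describe a search on a list of complete $16$-ary trees of depth $h$. Each edge can be tested, and the tests pass independently with probability at least $1/4$. Explore the first tree depth-first from its root, along edges that pass. Stop as soon as $s$ leaves have been reached. If the tree is exhausted with no leaf reached, move to the next tree, and stop if there is none. Give up if a tree is exhausted after some leaf was reached, or if $17h$ tests have been made.

Extend the sequence of tests by independent dummy tests. Call the run *good* if, for every $k\ge h$, more than $k/8$ of the first $k$ tests pass. By Hoeffding's inequality, the run fails to be good with probability at most $\sum_{k\ge h}e^{-k/32}\le33e^{-h/32}$.

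Suppose that $j\ge1$ trees have been started, $k$ tests have been made, and $i$ of the passes led to non-leaf vertices. The vertices reached so far have $16(i+j)-k$ untested child edges. All of these hang from the current branch, so there are at most $16h$ of them. There are none when a tree has just been exhausted. Thus $i<k/16+h$ always, and $i<k/16$ at an exhaustion. At most $s$ further passes lead to leaves. A good run therefore excludes each of the following.

- The search reaches $k=17h$. The number of passes would be less than $k/16+h+s=k/8$.
- A tree is exhausted after a leaf was reached. Then $k\ge h$, and the number of passes is less than $k/16+s\le k/8$.
- A total of $s$ trees are exhausted with no leaf reached. Then $k\ge16s=h$, and the number of passes is less than $k/16$.

Now run the search three times.

First, search $T_v$, passing edges directed away from the root. In a good run, either $v$ is found to be closed, or we find terminals $t_1,\dots,t_s$ reachable from $v$.

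Second, search the $s$ trees $T_w$ with $w\in W$, passing edges directed towards the root. A good run finds one $w$ and terminals $t_1',\dots,t_s'$ from which $w$ is reachable.

Third, search the $s$ channels between $t_i$ and $t_i'$. One test reads a pair of corresponding edges in the two halves of a channel. It passes if the first edge points away from $t_i$ and the second points towards $t'_i$, which has probability $1/4$. A good run finds a directed path from some $t_i$ to $t'_i$.

In all other cases we give up. No edge is read twice, and at most $17h+17h+34h$ edges are read. A union bound over the three runs completes the proof. ∎

For an end $\gamma$ of this decision tree, let $\psi_\gamma$ be the part of $\psi_v$ supported on the orientations that lead to $\gamma$. These vectors are orthogonal and sum to $\psi_v$. Put $a_\gamma(o)=\langle o|U|\psi_\gamma\rangle$. Below, a fraction with numerator zero is taken to be zero.

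**Lemma 7.** *Suppose that $\gamma$ exhibits a path from $v$ to $w$, and let $k=4h+1$. Then*
$$\mathbb E_U\sum_o\frac{|a_\gamma(o)|^{5/2}}{|u_o(w)|^{1/2}}\le 2^{7k/2}.$$

*Proof.* Suppose that $\gamma$ fixes the directions of $j$ edges, so that $\|\psi_\gamma\|^2=2^{-j}$. At each of the $k$ vertices of the path, select two modes. At an interior vertex these are the modes of the two path edges. At $v$ and at $w$ they are the mode of the path edge and the port mode.

In $\psi_\gamma$, each selected pair holds exactly one token, and hence exactly one photon. Swapping the modes in every pair reverses the path and moves the port token to $w$. The resulting vector $\psi'_\gamma$ is the part of $\psi_w$ in which the same $j$ edges have certain fixed directions.

For phases $y=(y_1,\dots,y_k)$, let $R(y)$ act on the $i$-th pair by the unitary
$$\frac12\begin{pmatrix}1+y_i&1-y_i\\1-y_i&1+y_i\end{pmatrix}.$$
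For phases $z=(z_1,\dots,z_j)$, let $Z(z)$ apply the phase $z_l$ to one mode of the $l$-th edge read. Both operators act within vertices. By Haar invariance, we may replace $U$ by $UR(y)Z(z)$, with $y$ and $z$ independent and uniform.

Fix $U$ and $o$. The modulus of $a_\gamma(o)$ becomes $|P(y)|$, and $u_o(w)$ becomes $Q(y,z)$, where
$$P(y)=\langle o|UR(y)|\psi_\gamma\rangle,\qquad Q(y,z)=\langle o|UR(y)Z(z)|\psi_w\rangle .$$
Since each pair holds one photon, $P$ has degree at most one in each variable. Let $c$ be the largest modulus of its coefficients. We may assume $c>0$.

For fixed $y$, the polynomial $Q$ has degree at most one in each $z_l$. Its monomials correspond to the orientations of the $j$ edges. Replacing $y_i$ by $-y_i$ composes $R(y)$ with the swap of the $i$-th pair. So one coefficient of $Q$ is
$$\langle o|UR(y)|\psi'_\gamma\rangle=P(-y).$$
Applying Lemma 3 in $z$ and then in $y$ gives
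$$\mathbb E_{y,z}\frac{|P(y)|^{5/2}}{|Q(y,z)|^{1/2}}\le(2^kc)^{5/2}\,2^j\,\mathbb E_y|P(-y)|^{-1/2}\le2^{j+7k/2}c^2\le2^{j+7k/2}\,\mathbb E_y|P(y)|^2 .$$
Finally, sum over $o$ and use $\sum_o|P(y)|^2=\|\psi_\gamma\|^2=2^{-j}$. ∎

*Proof of Proposition 1.* Fix $v$ and $W$ as in Lemma 6. Put $\beta_W(o)=\max_{w\in W}|u_o(w)|$ and $\xi=2^{-400h}$. Let $a(o)$ be the sum of $a_\gamma(o)$ over the ends that exhibit a path, and let $a'(o)$ be the sum over the ends that give up.

By Lemma 5, $u_o(v)=a(o)+a'(o)$ for silent $o$. By Lemma 6, $\sum_o|a'(o)|^2\le99e^{-h/32}$. The decision tree has at most $2^{68h}$ ends, so Hölder's inequality and Lemma 7 give
$$\mathbb E_U\sum_o\frac{|a(o)|^{5/2}}{\beta_W(o)^{1/2}}\le(2^{68h})^{5/2}\,2^{7(4h+1)/2}\le2^{185h}.$$

Suppose that $o$ is silent and $\beta_W(o)<\xi|u_o(v)|$. One of $|a(o)|$ and $|a'(o)|$ is at least $|u_o(v)|/2$. In either case
$$|u_o(v)|^2\le4|a'(o)|^2+6\,\xi^{1/2}\frac{|a(o)|^{5/2}}{\beta_W(o)^{1/2}} .$$
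It follows that
$$\mathbb E_U\sum_{o\text{ silent}}|u_o(v)|^2\,\mathbf 1\big[\beta_W(o)<\xi|u_o(v)|\big]\le396e^{-h/32}+6\cdot2^{-15h}.\tag{1}$$

Choose $\lfloor(M-1)/s\rfloor\ge2\cdot2^{2800h}$ disjoint sets $W$. Suppose that $|\bar u_o(v)|^2>M^{-2/3}$. A set with $\beta_W(o)\ge\xi|u_o(v)|$ then carries more than $\xi^2M^{-2/3}=2^{-2800h}$ of the mass of $|\bar u_o|^2$. So the indicator in (1) equals one for at least half of the sets. Averaging (1) over the sets yields
$$\mathbb E_U\sum_{o\text{ silent}}|u_o(v)|^2\,\mathbf 1\big[|\bar u_o(v)|^2>M^{-2/3}\big]=O(e^{-h/32}).$$
Sum over $v$ and divide by $\theta M$. ∎

### 3.3 Calculation of the Output Probabilities

Take $m$ donors and $m$ acceptors, all with the same $U$. We use superscripts $-$ for donors and $+$ for acceptors. In each eraser, label the ports by $[m]\times[K]$, using independent uniformly random bijections.

For each $e=(i,j,k)\in[m]^2\times[K]$, a *link* joins port $(j,k)$ of donor $i$ to port $(i,k)$ of acceptor $j$. The link is a beam splitter that puts one photon into the two port modes, in the state
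$$\frac{|\text{donor}\rangle+\tau g_e|\text{acceptor}\rangle}{\sqrt{1+\tau^2|g_e|^2}},\qquad\text{where }\ \tau^2=\frac{n}{\theta^2mM}.$$
The $g_e$ are independent standard complex Gaussians. The links act in the first layer, alongside the beam splitters of the edges, so the depth does not increase. We write $u_o(e)$ for the entry of $u_o$ at the relevant port of $e$.

A photon that crosses a link leaves a token at both of its ports. The amplitude for the set of crossed links to be $E$ is
$$Z^{-1/2}\prod_{e\in E}\tau g_e,\qquad\text{where }\ Z=\prod_e(1+x_e),\quad x_e=\tau^2|g_e|^2 .$$
The total photon count of an eraser shows how many links of $E$ meet it.

We now define the *record* of an outcome. If the counts show an eraser with more than one port token, the record is $\bot$. Otherwise, call an eraser *active* if it has one port token. Call a link *exposed* if the outcome of an active eraser reveals one of its ports. The record lists the active erasers that meet no exposed link, together with their outcomes. It is computable in polynomial time. Let $p$ be its law for a fixed network.

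We compare $p$ with a reference distribution $q$ on records
$$r=\big(I,J,(o_i)_{i\in I},(o'_j)_{j\in J}\big).$$
Under $q$, the sets $I,J\subseteq[m]$ are uniform of size $n$, the outcomes $o_i$ have law $\pi^-$, and the outcomes $o'_j$ have law $\pi^+$, all independently. Note that $q$ depends on $U$, but not on the labels or on $g$.

For $r$ in the support of $q$, $i\in I$ and $j\in J$, define $z_{ij}\in\mathbb C^K$ and $Y_{ij}\in\mathbb C$ by
$$z_{ij}(k)=\sqrt{mM}\;\bar u^-_{o_i}(i,j,k)\,\bar u^+_{o'_j}(i,j,k),\qquad Y_{ij}=\sum_kg_{ijk}\,z_{ij}(k).\tag{2}$$

**Proposition 2.** *Let $\nu_n=e^{-n}n^n/n!$. With probability at least $1-2m^3/M$ over $g$, every $r$ in the support of $q$ satisfies*
$$\frac{p(r)}{q(r)}=\Big(1+O\big(n^2/m\big)\Big)\,\nu_n\,\frac{|\operatorname{Per}Y|^2}{n!}.$$

*Proof.* Consider an outcome with record $r$ and set of exposed links $F$. Any set $E$ that contributes to its amplitude is a perfect matching of the active erasers. By Lemma 5, $E$ contains $F$. So $F$ is a matching that avoids $I$ and $J$, and $E\setminus F$ is an arbitrary perfect matching of $I$ with $J$. The amplitude is therefore
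$$Z^{-1/2}\,\frac{\tau^n\operatorname{Per}Y}{(mM)^{n/2}}\prod_{i\in I}\|u^-_{o_i}\|\prod_{j\in J}\|u^+_{o'_j}\|\;\prod_{e\in F}\tau g_e\,u^-_{o(e)}(e)\,u^+_{o'(e)}(e),$$
multiplied by the amplitudes of the inactive erasers. Here $o(e)$ and $o'(e)$ are the outcomes at the two ends of $e$.

Take the squared modulus and sum over all outcomes with the given $r$ and $F$. Each inactive eraser contributes $1$. For $e\in F$, we sum over the pairs $o(e),o'(e)$ that are not both silent. By Lemma 5 this contributes $(1-\theta^2)x_e$. Now sum over $F$, and put
$$\kappa=Z^{-1}\sum_F\prod_{e\in F}(1-\theta^2)x_e,\tag{3}$$
where $F$ ranges over the matchings that avoid $I$ and $J$. Since
$$q(r)=\binom mn^{-2}(\theta M)^{-2n}\prod_{i\in I}\|u^-_{o_i}\|^2\prod_{j\in J}\|u^+_{o'_j}\|^2,$$
we obtain
$$\frac{p(r)}{q(r)}=\kappa\binom mn^2\Big(\frac{\tau^2\theta^2M}{m}\Big)^n|\operatorname{Per}Y|^2=\kappa\,\frac{n^n}{m^{2n}}\binom mn^2|\operatorname{Per}Y|^2 .$$
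Appendix A shows that, with the stated probability, $\kappa=e^{-n}(1+O(n^2/m))$ for all $I$ and $J$. Also $\binom mn=(1+O(n^2/m))\,m^n/n!$. ∎

### 3.4 The Reduction

*Proof of Theorem 1(a).* Call a quantity *small* if it is at most $Cn^C2^{-h/C}$ for an absolute constant $C$. Say that an event is *likely* if its complement has small probability. By Markov's inequality, a nonnegative random variable with small mean is likely to be small. We use the sampler and Lemma 2 with $\eta=M^{-10}$.

**Step 1: choosing a record.** Draw $U$. To sample from $\pi^\pm$, choose a uniform port $v$ and run the sampler on a single eraser with input $\psi_v$. Repeat with a fresh $v$ until the outcome is silent, at most $h$ times. By Lemma 5, the resulting law is within $O(h\eta+2^{-h})$ of $\pi^\pm$. In this way we draw a record $r$. At a small cost in the failure probability, we may analyze the algorithm as if $r\sim q$ exactly.

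**Step 2: estimating its vectors.** Let $o$ be one of the $2n$ outcomes in $r$. For ports $v\ne w$ and $\zeta\in\{\pm1,\pm i\}$, the state $(\psi_v+\zeta\psi_w)/\sqrt2$ has one photon shared between two port modes. One more beam splitter in the first layer prepares it. On this input, $o$ has probability $|u_o(v)+\zeta u_o(w)|^2/2$.

Apply Lemma 2 to these networks and to those with inputs $\psi_v$, using the distribution $\pi$ and $t=\theta M^{-4}$. There are $O(M^2)$ networks. Except with probability $O(M^{-4})$, all the estimates have error at most $M^{-5}\|u_o\|^2$. By polarization, we obtain every entry of the matrix $u_ou_o^*$ with error $O(M^{-5})\|u_o\|^2$.

The trace gives $\|u_o\|^2$ with relative error $O(M^{-4})$. The column with the largest estimated diagonal entry has true norm at least $\|u_o\|^2/\sqrt{2M}$. Normalizing its estimate gives $\bar u_o$, up to a phase, with error $O(M^{-4})$. Such phases multiply whole rows or columns of $Y$ and do not affect $|\operatorname{Per}Y|$, so we absorb them into the vectors $\bar u_o$. From the norms we also obtain an estimate $\hat q$ of $q(r)$ with small relative error.

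**Step 3: choosing the links.** Draw the labels of the ports. Lemma 4 and Proposition 1 give, for each $(i,j)\in I\times J$,
$$\mathbb E\,\big|\|z_{ij}\|^2-1\big|=O(e^{-h/32})+m^{1/2}M^{-1/6},$$
which is small. Evaluate the formula for $z_{ij}$ in (2) on the estimates from Step 2. When those estimates succeed, the error is $O(\sqrt{mM}\,M^{-4})$. Normalize the result to a unit vector $\tilde z_{ij}$, choosing any unit vector if the result is zero. Then for some small number $\rho$ it is likely that
$$\|\tilde z_{ij}-z_{ij}\|\le\rho\qquad\text{for all }i\in I,\ j\in J.\tag{4}$$

**Step 4: hiding $X$.** Index the rows and columns of the input $X$ by $I$ and $J$. For $(i,j)\in I\times J$, draw the vector $(g_{ijk})_k$ from the standard Gaussian law conditioned on
$$\sum_kg_{ijk}\,\tilde z_{ij}(k)=X_{ij}.$$
Draw all other $g_e$ independently. The matrix $X$ is Gaussian and has not been used before, and each $\tilde z_{ij}$ is a unit vector. By unitary invariance, $g$ is a standard Gaussian vector independent of everything in Steps 1–3.

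Condition on Steps 1–3 and assume (4). The pairs $(X_{ij},Y_{ij})$ are independent and centered, with $\mathbb E|X_{ij}-Y_{ij}|^2\le\rho^2$. The terms of $\operatorname{Per}X-\operatorname{Per}Y$ that belong to different permutations are orthogonal. Telescoping each term gives
$$\mathbb E|\operatorname{Per}X-\operatorname{Per}Y|^2\le n!\,\big(n\rho(1+\rho)^n\big)^2 .$$
Since $\mathbb E|\operatorname{Per}X|^2=n!$, the Cauchy–Schwarz inequality shows that
$$\mathbb E\,\big||\operatorname{Per}X|^2-|\operatorname{Per}Y|^2\big|\big/n!\quad\text{is small.}\tag{5}$$

**Step 5: estimating the permanent.** The labels and $g$ are independent of $(U,r)$. So, given the whole network, $r$ still has law $q$. Apply Lemma 2 to the record of this network, with $t=M^{-5}$. It is likely that $|\hat p(r)-p(r)|\le M^{-5}q(r)$. We output
$$\frac{n!\,\hat p(r)}{\nu_n\,\hat q}.$$

By Stirling's formula, $\nu_n\ge1/(3\sqrt n)$. By Proposition 2, it is therefore likely that the output differs from $|\operatorname{Per}Y|^2$ by at most a small multiple of $n!+|\operatorname{Per}Y|^2$. By (5) and Markov's inequality, it is likely to differ from $|\operatorname{Per}X|^2$ by at most a small multiple of $n!$.

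Our choice of $h$ makes this multiple at most $\varepsilon$ and the total failure probability at most $\delta$. The running time is $\operatorname{poly}(n)\,2^{O(h)}=\operatorname{poly}(n,1/\varepsilon,1/\delta)$. ∎

## 4 Exact Sampling

We use the fact that approximating $(\operatorname{Per}A)^2$ within any fixed factor is $\#\mathsf P$-hard for rational matrices $A$ [1, Section 4]. We may assume that $A$ has integer entries and no zero row or column.

**Lemma 8.** *From $A$ one can construct in polynomial time a network of depth three, an outcome, and a number $c\ge2^{-\operatorname{poly}(|A|)}$, such that the outcome has probability $c\,(\operatorname{Per}A)^2$. Here $|A|$ is the bit length of $A$.*

*Proof.* Regard $\operatorname{Per}A$ as the weighted sum of the perfect matchings of a bipartite graph. We apply two standard operations that preserve this sum (compare [5]).

First, while some vertex has degree greater than three, replace it by a path $x_1yx_2$ with unit weights. Give two of its edges to $x_1$ and the rest to $x_2$. A perfect matching pairs $y$ with one of $x_1,x_2$, and the other plays the role of the old vertex.

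Second, replace each edge of weight $a$ by a path of three edges with weights $a,1,1$. A perfect matching uses either both outer edges or the middle one.

The new graph is bipartite and has maximum degree three. No two vertices of degree three are adjacent. Let $A'$ be its weighted biadjacency matrix, so that $\operatorname{Per}A'=\operatorname{Per}A$.

Take one mode for each edge. A left vertex of degree $d$ receives one photon. In the first $d-1$ layers it spreads this photon over its edges, with amplitudes proportional to their weights. A right vertex of degree $d'$ uses the last $d'-1$ layers to apply to its edges a unitary with first row $(1,\dots,1)/\sqrt{d'}$.

On every edge, $(d-1)+(d'-1)\le3$. So three layers suffice, and on each mode the left gates precede the right gates. Consider the outcome with one photon in the first mode of each right vertex. Up to a phase, its amplitude is the permanent of $A'$ after dividing each row by its norm and each column by the square root of its degree. ∎

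*Proof of Theorem 1(b).* Round the gates so that the amplitude in Lemma 8 changes by at most $\sqrt c/10$. Polynomially many bits suffice. Since $\operatorname{Per}A$ is an integer, the outcome now has probability at most $c/100$ if $\operatorname{Per}A=0$. Otherwise its probability lies between $0.81$ and $1.21$ times $c\,(\operatorname{Per}A)^2$. Applying Lemma 1 to the sampler distinguishes the two cases and approximates $(\operatorname{Per}A)^2$ within a constant factor. Hence $\mathsf P^{\#\mathsf P}\subseteq\mathsf{BPP}^{\mathsf{NP}}$. The reverse inclusion follows from [17]. ∎

## A Omitted Calculation in Section 3.3

We estimate the quantity $\kappa$ in (3). Put $\lambda=\tau^2mM=n/\theta^2\le4n$. For an eraser $c$, let $x(c)$ be the sum of $x_e$ over its $M$ links. This sum has mean $\lambda/m$ and variance $(\lambda/m)^2/M$. By Chebyshev's inequality, with probability at least $1-2m^3/M$, all $2m$ erasers satisfy
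$$|x(c)-\lambda/m|\le\lambda/m^2 .$$
On this event,
$$\sum_ex_e=\lambda+O(n/m),\qquad\sum_ex_e^2\le\sum_cx(c)^2=O(n^2/m).$$
Hence $\prod_e(1+tx_e)=\exp(t\lambda+O(n^2/m))$ for every $t\in[0,1]$.

Let $t=1-\theta^2$. Form a random set of links by including each $e$ independently with probability $tx_e/(1+tx_e)\le x_e$. The sum in (3) equals $\prod_e(1+tx_e)$ times the probability that this set is a matching avoiding $I$ and $J$. By a union bound, that probability is at least
$$1-\sum_cx(c)^2-2n\max_cx(c)=1-O(n^2/m).$$
Dividing by $Z=\exp(\lambda+O(n^2/m))$ gives
$$\kappa=e^{-\theta^2\lambda}\big(1+O(n^2/m)\big)=e^{-n}\big(1+O(n^2/m)\big).$$
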